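\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rank}{\mathsf{r}}
\newcommand{\LieG}{\mathfrak{g}}
\newcommand{\LieA}{\mathfrak{a}}
\newcommand{\LieN}{\mathfrak{n}}
\newcommand{\LieH}{\mathfrak{h}}
\newcommand{\LieL}{\mathfrak{l}}
\newcommand{\LieS}{\mathfrak{s}}
\newcommand{\cone}{\mathcal{L}_\Gamma}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\nc}{\mathrm{nc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
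\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic expansions for local mixing]{Asymptotic expansions for local mixing on Anosov homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a Zariski dense Anosov subgroup, with respect to any parabolic subgroup, of a connected semisimple real algebraic group $G$. We prove that the Bowen--Margulis--Sullivan correlations of H\"older functions, holonomy included, have a complete asymptotic expansion along the diagonal action. The expansion is uniform over compact sets of directions in the interior of the limit cone and needs no Diophantine condition. If $G$ has no compact factors, it can be truncated so as to leave an exponentially small error. The main ingredient is a Dolgopyat estimate valid at all frequencies. We also obtain an expansion for matrix coefficients in $L^2(\Gamma\backslash G)$ in the case of a minimal parabolic subgroup, and exponential mixing of every translation flow.
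\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple real algebraic group of real rank $\rank$, let $\LieA$ be a Cartan subspace, and write $a_v=\exp(v)$ for $v\in\LieA$. Suppose first that $\Gamma<G$ is torsion-free, Zariski dense, and Anosov with respect to a minimal parabolic subgroup. A vector $\sv$ in the interior of the limit cone $\cone$ determines a Bowen--Margulis--Sullivan (BMS) measure $m$ on $\Gamma\backslash G$, which has finitely many $\exp(\LieA)$-ergodic components $Z$ \cite{LO24}. Chow and Sarkar \cite{CS23} proved that for some $\kappa>0$ and all $\phi_1,\phi_2\in C_{\mathrm c}(\Gamma\backslash G)$,
\begin{equation}\label{eq:CS}
\lim_{t\to+\infty}t^{\frac{\rank-1}{2}}\int_{\Gamma\backslash G}\phi_1(xa_{t\sv})\phi_2(x)\,dm(x)=\kappa\sum_Z m|_Z(\phi_1)\,m|_Z(\phi_2).
\end{equation}
They also proved a Gaussian version for displacements transverse to $\sv$, and they later asked for the rate of convergence \cite[\S1.1]{CS24}. The following theorem gives the answer for all such $\Gamma$.

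\begin{theorem}\label{thm:simple}
For all compactly supported H\"older functions $\phi_1,\phi_2$ on $\Gamma\backslash G$, there exist numbers $c_0,c_1,\dotsc$ such that for every $N\geq0$,
\[
t^{\frac{\rank-1}{2}}\int_{\Gamma\backslash G}\phi_1(xa_{t\sv})\phi_2(x)\,dm(x)=\sum_{k<N}c_kt^{-k}+O_N(t^{-N})\qquad\text{as }t\to+\infty.
\]
If $G$ has no compact factors, there exists $c>0$ such that the choice $N=\lfloor ct\rfloor$ leaves an error $O(e^{-ct})$.
\end{theorem}

Our main theorem allows an arbitrary parabolic subgroup, and lets the direction vary independently of the measure. We summarize the notation, which is set up in Sections~\ref{sec:prelim} and~\ref{sec:anosov}. Let $\Theta$ be a nonempty set of simple roots, $\rank=\#\Theta$, and $\Gamma$ a torsion-free Zariski dense $\Theta$-Anosov subgroup. The phase space $\Omega$ carries a right action of $A_\Theta\times M_\Theta$, where $A_\Theta\cong\R^\rank$ and $M_\Theta$ is the compact holonomy group. For a minimal parabolic subgroup, $\Omega$ is the support of the BMS measures in $\Gamma\backslash G$. Let $\psi_\Gamma$ be the growth indicator, $\psi_\sv$ its tangent form at $\sv\in\interior\cone$, and $\cD$ the set of these forms. For $\varphi,\psi\in\cD$, let $m_{\varphi,\psi}$ be the measure on $\Omega$ built from the forward Patterson--Sullivan measure of $\varphi$ and the backward one of $\psi$. Then $m_\psi=m_{\psi,\psi}$ is the BMS measure. The space $\Omega$ is a finite union of closed invariant \emph{components} $Z$ with null overlaps (Lemma~\ref{lem:recode}).

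\begin{theorem}\label{thm:main}
Let $\psi\in\cD$. There exist bilinear forms $c_k(\sv;\cdot,\cdot)$, $k\geq0$, on compactly supported H\"older functions on $\Omega$, which are real analytic in the unit vector $\sv\in\interior\cone$ and have the following properties. First,
\[
c_0(\sv;\phi_1,\phi_2)=\kappa(\sv)\sum_Z m_{\psi,\psi_\sv}|_Z(\phi_1)\;m_{\psi_\sv,\psi}|_Z(\phi_2)\qquad\text{with }\kappa(\sv)>0.
\]
Second, let $\eta\in(0,1]$, let $\mathcal B\subset\Omega$ be compact, and let $\mathcal V\subset\interior\cone$ be a compact set of unit vectors. Then there exist $C>0$ and $s\geq1$ such that
\begin{multline}\label{eq:main}
\Biggl|t^{\frac{\rank-1}{2}}e^{t(\psi(\sv)-\psi_\Gamma(\sv))}\int_\Omega\phi_1(xa_{t\sv})\phi_2(x)\,dm_\psi(x)-\sum_{k<N}c_k(\sv;\phi_1,\phi_2)t^{-k}\Biggr|\\
\leq C^{N+1}(N!)^s\,t^{-N}\|\phi_1\|_{C^\eta}\|\phi_2\|_{C^\eta}
\end{multline}
for all $N\geq0$, $t\geq1$, $\sv\in\mathcal V$, and $\phi_1,\phi_2\in C^\eta$ supported in $\mathcal B$. One can take $s=1$ if $G$ has no compact factors, or if $\phi_1$ and $\phi_2$ are $M_\Theta$-invariant.
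\end{theorem}

Taking $N$ to be a small multiple of $t^{1/s}$ makes the right hand side $O(e^{-ct^{1/s}})$. Thus Theorem~\ref{thm:simple} is the case of a minimal parabolic subgroup with $\psi=\psi_\sv$.

\begin{remark}
Let $\psi=\psi_\sv$, with $\sv$ a unit vector.
\begin{enumerate}
\item Put $I(u)=-\frac12d^2\psi_\Gamma(\sv)(u,u)$. Applying Theorem~\ref{thm:main} in the direction of $t\sv+u$ and expanding $\psi_\Gamma$ gives, uniformly for $u\in\ker\psi$ with $\|u\|\leq t^{2/3}$ and large $t$,
\begin{multline*}
t^{\frac{\rank-1}{2}}\int_\Omega\phi_1(xa_{t\sv+u})\phi_2(x)\,dm_\psi(x)\\
=e^{-I(u)/t}\Bigl(c_0(\sv;\phi_1,\phi_2)+O\Bigl(\frac{1+\|u\|}{t}+\frac{\|u\|^3}{t^2}\Bigr)\Bigr).
\end{multline*}
This is an effective form of the Gaussian asymptotic of \cite{CS23}. Comparison with \eqref{eq:CS} shows that, for a minimal parabolic subgroup, our components agree with those of \cite{LO24} up to null sets.
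\item Replacing $\phi_1$ by $\phi_1(\,\cdot\,a_\sv)$ changes $c_1$ by $-\frac{\rank-1}{2}c_0$. So for $\rank\geq2$ the form $c_1$ is nonzero, and the rate $1/t$ in \eqref{eq:CS} cannot be improved.
\item We do not know whether $s=1$ holds for all test functions when $G$ has compact factors. Our method would need a spectral gap for dense subgroups of compact semisimple groups, which is open in general.
\end{enumerate}
\end{remark}

We give two applications. The first refines the asymptotic formula of Edwards--Lee--Oh \cite{ELO23,ELO22} for matrix coefficients, which supplies the leading coefficient. Let $2\rho$ be the sum of the positive roots with multiplicity.

\begin{theorem}\label{thm:haar}
Let $\Gamma$ be Anosov with respect to a minimal parabolic subgroup. Then \eqref{eq:main} holds for compactly supported H\"older functions on $\Gamma\backslash G$, with suitable bilinear forms $c_k$, when $(\Omega,m_\psi)$ is replaced by $\Gamma\backslash G$ with its Haar measure and $\psi$ is replaced by $2\rho$. One can take $s=1$ if $G$ has no compact factors.
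\end{theorem}

The second concerns the compact space $\Omega/\exp(\ker\psi)$, whose quotient by $M_\Theta$ is the phase space of the \emph{translation flow} of $\psi$.

\begin{theorem}\label{thm:translation}
Let $\psi\in\cD$, $\psi(\sv)=1$, and $\eta\in(0,1]$. Let $Z$ be a component and $\bar m$ the probability measure on $Z/\exp(\ker\psi)$ induced by $m_\psi$. There exist $C,c>0$ and $s\geq1$ such that for all $\eta$-H\"older functions $\phi_1,\phi_2$ on $\Omega/\exp(\ker\psi)$ and $t\geq0$,
\[
\Bigl|\int\phi_1(xa_{t\sv})\phi_2(x)\,d\bar m(x)-\bar m(\phi_1)\bar m(\phi_2)\Bigr|\leq Ce^{-ct^{1/s}}\|\phi_1\|_{C^\eta}\|\phi_2\|_{C^\eta}.
\]
One can take $s=1$ in the same cases as in Theorem~\ref{thm:main}. In particular, every translation flow is exponentially mixing.
\end{theorem}

Without holonomy, the leading term is due to Thirion \cite{Thi09} for ping-pong groups and to Sambarino \cite{Sam15,Sam24} for Anosov subgroups. Edwards--Lee--Oh \cite[Appendix A]{ELO26} recently made it locally uniform in the direction. The closest earlier result to Theorem~\ref{thm:main} is \cite[Theorem 1.8]{GLW26}, by Guedes Bonthonneau, Lefeuvre, and Weich. It is a complete expansion under a Diophantine hypothesis on $\Gamma$, for smooth functions without holonomy, along the direction attached to the measure. Kim--Oh--Pan \cite{KOP26} proved an expansion of the same kind for several classes of relatively Anosov representations of Fuchsian groups with cusps. We do not treat groups with cusps.

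Exponential mixing of the translation flow was proved by Delarue--Monclair--Sanders \cite{DMS24} for projective Anosov subgroups, and by Chow--Sarkar \cite{CS24} for directions outside an exceptional cone. Theorem~\ref{thm:translation} removes that cone and adds holonomy. In rank one, exponential mixing with holonomy is due to Sarkar--Winter \cite{SW21} and Chow--Sarkar \cite{CS22}.

\subsection*{On the proofs}
The key result is Theorem~\ref{thm:spectral}, a bound of Dolgopyat type \cite{Dol98,Dol02} for transfer operators twisted by unitary representations $\pi$ of the identity component of $A_\Theta\times M_\Theta$. The obstacle noted in \cite[\S1.1]{CS24} is that the usual non-concentration property fails in higher rank. Indeed, cylinders shrink at different rates $t_\alpha$ along different simple roots $\alpha$.

We attach to each $\alpha\in\Theta$ an ideal of the holonomy Lie algebra, and let $|\pi|_\alpha$ be the frequency of $\pi$ on that ideal. We then measure a cylinder by $\max_\alpha|\pi|_\alpha t_\alpha$. This quantity bounds the oscillation of the twist from above, and Zariski density shows that it also bounds the non-integrability from below. Both bounds are uniform in $\pi$. A variance identity turns them into a contraction.

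Several of these ideas have precedents. Metrics defined by sizes of cylinders are used by Stoyanov \cite{Sto11}. Non-concentration at scales adapted to the simple roots is used in \cite{KOP26}. A uniform gap for all abelian frequencies was proved by Li \cite{Li22} for random walks on split groups, using sum-product estimates. For compact factors we rely on a theorem of Varj\'u \cite{Var13}. The passage from spectral bounds to an expansion follows the scheme of \cite{BL98,Ana00,DNP22}, and Theorem~\ref{thm:haar} uses Roblin's transversality argument \cite{Rob03,ELO23}.

\subsection*{Organization of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:anosov} fix notation and recall the facts we quote. Section~\ref{sec:coding} sets up the coding and the holonomy cocycle. Section~\ref{sec:nonint} proves non-integrability, and Section~\ref{sec:spectra} deduces the spectral bounds. Theorem~\ref{thm:main} is proved in Section~\ref{sec:mixing} and the applications in Section~\ref{sec:applications}.

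\section{Preliminaries}\label{sec:prelim}

Let $K<G$ be a maximal compact subgroup compatible with $\LieA$. Denote by $\LieG_\beta$ the restricted root spaces and by $\Pi$ the simple roots. We use the $K$-invariant inner product on $\LieG$ given by the Killing form and the Cartan involution. For nonempty $\Theta\subset\Pi$, put
\[
\LieA_\Theta=\bigcap_{\alpha\in\Pi\setminus\Theta}\ker\alpha,\qquad A_\Theta=\exp\LieA_\Theta,\qquad L=Z_G(\LieA_\Theta),\qquad \LieL=\operatorname{Lie}L.
\]
For nonzero $\mathbf k\in\Z_{\geq0}^\Theta$, let $\LieN^-_{\mathbf k}$ be the sum of the $\LieG_\beta$ such that the coefficient of each $\alpha\in\Theta$ in $\beta$ is $k_\alpha$. Let $\LieN^+_{\mathbf k}$ be the sum of the corresponding $\LieG_{-\beta}$. These spaces are $L$-invariant. We write $\LieN^\pm_\alpha$ when $\mathbf k$ is the basis vector of $\alpha$. The Lie algebra $\LieN^\pm=\bigoplus_{\mathbf k}\LieN^\pm_{\mathbf k}$ is generated by the $\LieN_\alpha^\pm$. We denote components of a vector $X$ by $X_{\mathbf k}$ and $X_\alpha$.

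Let $N^\pm=\exp\LieN^\pm$ and $\mathcal F^\pm=G/LN^\mp$, and let $g^\pm\in\mathcal F^\pm$ be the images of $g\in G$. Pairs of the form $(g^+,g^-)$ are called \emph{transverse}. The map $n\mapsto(gn)^\pm$ is an algebraic isomorphism from $N^\pm$ onto the set of flags transverse to $g^\mp$.

\subsection{The holonomy group}
Let $\LieS$ be the ideal of $\LieL$ generated by its root spaces, and $S\lhd L$ the corresponding connected subgroup. Then
\[
H:=L/S=A_\Theta\times M_\Theta
\]
with $M_\Theta$ compact. If $\Theta=\Pi$, then $S$ is trivial and $H=MA$. Let $\sa\colon H\to\LieA_\Theta$ be the logarithm of the first coordinate. Define $b^\pm\colon G\to\LieA_\Theta$ by $g\in K\exp(\pm b^\pm(g))SN^\mp$. Then $b^\pm(g\ell n)=b^\pm(g)\pm\sa(\ell)$ for $\ell\in L$ and $n\in N^\mp$.

Fix an $\Ad(H)$-invariant inner product on $\LieH=\operatorname{Lie}H$. Let $p\colon\LieG\to\LieH$ be the projection with kernel $\LieN^+\oplus\LieS\oplus\LieN^-$. For $\alpha\in\Theta$, define the $\Ad(H)$-invariant subspace
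\[
\LieH_\alpha=p[\LieN_\alpha^-,\LieN_\alpha^+].
\]
Let $G_\nc$ be the product of the noncompact simple factors of $G$, and $H_\nc$ the identity component of the kernel of $H\to G/G_\nc$. Then $H_\nc\supset A_\Theta$. The group $\mathsf C=H^\circ/H_\nc$ is a finite cover of $G/G_\nc$, so it is compact, connected, and semisimple. It is trivial if $G$ has no compact factors.

\begin{lemma}\label{lem:ideals}
We have $\LieH_\alpha=p[\LieG_\alpha,\LieG_{-\alpha}]$ and $\sum_{\alpha\in\Theta}\LieH_\alpha=\operatorname{Lie}H_\nc$.
\end{lemma}

\begin{proof}
For $W\in\LieS$, $Y\in\LieN^-_\alpha$, and $X\in\LieN_\alpha^+$, we have $p[[W,Y],X]=-p[Y,[W,X]]$. Since $\LieG_\alpha$ generates the $\LieS$-module $\LieN^-_\alpha$, this gives $\LieH_\alpha=p[\LieG_\alpha,\LieN^+_\alpha]$. The bracket of $\LieG_\alpha$ with any root space of $\LieN_\alpha^+$ other than $\LieG_{-\alpha}$ lies in $\LieS$. This proves the first claim.

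Let $\mathfrak z$ be the Killing orthogonal of $\sum_\alpha[\LieN^-_\alpha,\LieN^+_\alpha]$ in $\LieL$. It is an ideal of $\LieL$ which centralizes every $\LieN^\pm_\alpha$, hence an ideal of $\LieG$. Therefore $\LieL=\mathfrak z\oplus\sum_\alpha[\LieN^-_\alpha,\LieN^+_\alpha]$, and each simple factor of $\mathfrak z$ is compact or contained in $\LieS$. As $N^\pm\subset G_\nc$, the second claim follows.
\end{proof}

\subsection{Frequencies}
The irreducible unitary representations of $H^\circ$ are the $\pi=e^{i\xi\circ\sa}\otimes\varpi$, where $\xi\in\LieA_\Theta^*$ and $\varpi$ is an irreducible representation of $M_\Theta^\circ$. If $(W_j)$ is an orthonormal basis of $\LieH_\alpha$, then $\sum_jd\pi(W_j)^2$ is scalar by Schur's lemma. So there is $|\pi|_\alpha\geq0$ such that
\begin{equation}\label{eq:casimir}
\sum_j\|d\pi(W_j)\omega\|^2=|\pi|_\alpha^2\|\omega\|^2\qquad\text{for all }\omega\in V_\pi.
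\end{equation}
In particular, $\|d\pi(W)\|\leq|\pi|_\alpha\|W\|$ for $W\in\LieH_\alpha$. Put $|\pi|=\max_\alpha|\pi|_\alpha$. Define $\|\pi\|\geq|\pi|$ as in \eqref{eq:casimir}, using all of $\LieH$.

A unitary representation of a compact connected Lie group with sufficiently small derivative is trivial. Hence Lemma~\ref{lem:ideals} gives, for every $\delta>0$, some $\delta'>0$ such that
\begin{equation}\label{eq:smallfreq}
|\pi|<\delta'\quad\Longrightarrow\quad\|\xi\|<\delta\text{ and }\varpi\text{ factors through }\mathsf C.
\end{equation}

\section{Anosov subgroups}\label{sec:anosov}

A finitely generated subgroup $\Gamma<G$ is \emph{$\Theta$-Anosov} if $\alpha(\mu(\gamma))\geq c|\gamma|-C$ for all $\alpha\in\Theta$ and $\gamma\in\Gamma$, for some $c,C>0$. Here $\mu$ is the Cartan projection and $|\gamma|$ is the word length. From now on $\Gamma$ is torsion-free, Zariski dense, and $\Theta$-Anosov. We use the following known facts; see \cite{Ben97,GW12,BCLS15,Sam24,CS24}.

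\begin{enumerate}
\item The group $\Gamma$ is word hyperbolic. Its limit sets $\Lambda^\pm\subset\mathcal F^\pm$ are minimal and equivariantly homeomorphic to $\partial\Gamma$. The set $\Lambda^{(2)}\subset\Lambda^+\times\Lambda^-$ of transverse pairs corresponds to pairs of distinct points of $\partial\Gamma$.
\item The limit cone $\cone\subset\LieA_\Theta$ has nonempty interior. On this interior, the growth indicator $\psi_\Gamma$ is positive, analytic, homogeneous, and strictly concave except along rays. Each $\psi_\sv=d\psi_\Gamma(\sv)$ is positive on $\cone\setminus\{0\}$. We put $\cD=\{\psi_\sv:\sv\in\interior\cone\}$.
\item For each $\varphi\in\cD$ there are Patterson--Sullivan probability measures $\nu^\pm_\varphi$ on $\Lambda^\pm$. They satisfy, for $\gamma\in\Gamma$,
\begin{equation}\label{eq:conformal}
e^{\varphi(b^\pm(\gamma g))}\,d\nu^\pm_\varphi(\gamma g^\pm)=e^{\varphi(b^\pm(g))}\,d\nu_\varphi^\pm(g^\pm).
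\end{equation}
\item Let $\widetilde\Omega=\{gS\in G/S:(g^+,g^-)\in\Lambda^{(2)}\}$ and $\psi\in\cD$. The action of $\Gamma$ on $\widetilde\Omega/M_\Theta\exp(\ker\psi)\cong\Lambda^{(2)}\times\R$ is proper and cocompact. The translation flow on the quotient is transitive.
\end{enumerate}

Every nonempty open subset of $\Lambda^\pm$ has finitely many $\Gamma$-translates covering $\Lambda^\pm$. It therefore has positive $\nu^\pm_\varphi$-measure and is Zariski dense in $\mathcal F^\pm$.

The space $\widetilde\Omega$ is a principal $H$-bundle over $\Lambda^{(2)}$. Put $\Omega=\Gamma\backslash\widetilde\Omega$. With $dh$ the Haar measure on the fibers, the measure
\[
dm_{\varphi,\psi}(gS)=e^{\varphi(b^+(g))+\psi(b^-(g))}\,d\nu^+_\varphi(g^+)\,d\nu^-_\psi(g^-)\,dh
\]
descends to an $M_\Theta$-invariant measure on $\Omega$. H\"older regularity on $\Omega$ refers to local lifts to the manifold $G/S$. The resulting norms are all equivalent for functions supported in a fixed compact set.

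\section{Coding and holonomy}\label{sec:coding}

Fix $\psi\in\cD$. Below, $C$ and $c$ denote positive constants which may change from line to line. They never depend on words, on points, or on the representation $\pi$.

\subsection{Markov coding}
The translation flow has Markov sections of arbitrarily small size; see \cite{Pol87,BCLS15,CLT20}, \cite[\S4]{CS23}, and \cite[Appendix A]{ELO26}. Lifting the rectangles to $\Lambda^{(2)}\times\R$ and projecting them to $\Lambda^{(2)}$ puts this known result in the following form. A \emph{word} $w\colon j\to k$ is a finite directed path in a labeled graph. Its length is $|w|$, and $\gamma_w$ is the product of its labels.

\begin{proposition}\label{prop:markov}
There exist $\theta_0\in(0,1)$, a finite strongly connected directed graph with edge labels $\gamma_\se\in\Gamma$, and, for each vertex $j$, compact sets $U_j^\pm\subset\Lambda^\pm$ with the following properties. Each $U_j^\pm$ is the closure of its nonempty interior, $R_j:=U_j^+\times U_j^-\subset\Lambda^{(2)}$, and:
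\begin{enumerate}
\item $U_j^+=\bigcup_{\se\colon j\to k}\gamma_\se U_k^+$ and $U_k^-=\bigcup_{\se\colon j\to k}\gamma_\se^{-1}U_j^-$, where the sets in each union have disjoint interiors;
\item for $w\colon j\to k$, the sets $\gamma_wU_k^+$ and $\gamma_w^{-1}U_j^-$ have diameter at most $C\theta_0^{|w|}$;
\item if neither coordinate of a pair in $\Lambda^{(2)}$ lies in a $\Gamma$-translate of some $\partial U_j^\pm$, then the $(\gamma,j)$ for which the pair lies in $\gamma R_j$ form one sequence $(\gamma_n,j_n)_{n\in\Z}$, in which $\gamma_n^{-1}\gamma_{n+1}$ labels an edge $j_n\to j_{n+1}$.
\end{enumerate}
\end{proposition}

Let $\Sigma^+$ be the space of forward infinite paths. Let $\Sigma$ be the space of pairs $(y,x)$, where $x\in\Sigma^+$ and $y$ is a backward infinite path ending at the initial vertex $j$ of $x$. Concatenations are always assumed admissible. We write $[u]\subset\Sigma^+$ for the cylinder of a word $u$, and $x\wedge x'$ for the longest common prefix of two paths with the same initial vertex. By (1) and (2), $x$ and $y$ determine flags $x^+\in U_j^+$ and $y^-\in U_j^-$, and every point of $U_j^\pm$ arises in this way. We have $(wx)^+=\gamma_wx^+$ and $(yw)^-=\gamma_w^{-1}y^-$.

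\subsection{The first return cocycle}
For each vertex $j$, fix a backward path $y_j$ ending at $j$ and $g_j\in G$ with $g_j^-=y_j^-$. For a word $w$ starting at $j$, write $\bar w=y_jw$. For $(y,x)\in\Sigma$ at the vertex $j$, and $x'$ also starting at $j$, define:
\begin{itemize}
\item $F(x)\in g_jN^+$ by $F(x)^+=x^+$;
\item $n^-(y,x)\in N^-$ and $F(y,x)=F(x)n^-(y,x)$ by $F(y,x)^-=y^-$;
\item $n^+(y,x,x')\in N^+$ by $(F(y,x)n^+(y,x,x'))^+=(x')^+$.
\end{itemize}
All of these are smooth functions of the flags and take values in compact sets. Define $\ell_w(x)\in L$ by $\gamma_wF(x)\in F(wx)\ell_w(x)N^-$, and put $\sK_w(x)=\sa(\ell_w(x))$. Then
\begin{equation}\label{eq:cocycle}
\gamma_wF(yw,x)=F(y,wx)\ell_w(x),\qquad\ell_{wu}(x)=\ell_w(ux)\ell_u(x).
\end{equation}
After increasing $\theta_0$, we have
\begin{equation}\label{eq:anosov}
c|w|-C\leq\psi(\sK_w(x))\leq C|w|,\qquad\|\Ad(\ell_w(x))|_{\LieN^+}\|\leq C\theta_0^{|w|}.
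\end{equation}
Indeed, $\psi(\sK_w(x))$ differs by a bounded amount from the time taken by $|w|$ returns to the section. The operator $\Ad(\ell_w(x))|_{\LieN^+}$ is the derivative of $\gamma_w$ at $x^+$ in the charts given by $F$. So the second estimate is the contraction in the dynamical definition of an Anosov subgroup \cite[Definition 2.10]{GW12}.

Put $\Delta_w(x,x')=\ell_w(x)^{-1}\ell_w(x')$. We will use the two identities
\begin{gather}
F(uz)^{-1}F(uz')=\ell_u(z)\,n^+(\bar u,z,z')\,\ell_u(z)^{-1},\label{eq:unstable}\\
n^-(\bar w,x)^{-1}F(x)^{-1}F(x')\in N^+\Delta_w(x,x')N^-.\label{eq:temporal}
\end{gather}
Both follow from $\gamma_wF(\bar w,x)=F(wx)\ell_w(x)$. For the first, the two sides lie in $N^+$ and move $F(uz)$ to the same forward flag. For the second, insert $\gamma_wF(x)=F(wx)\ell_w(x)n^-(\bar w,x)^{-1}$ into $\gamma_wF(x')\in F(wx)N^+\ell_w(x')N^-$.

By \eqref{eq:temporal}, $\Delta_w(x,x')$ is a smooth function of $\bar w^-$, $x^+$, $(x')^+$. Hence it stays in a compact set and lies within $C\theta_0^{|x\wedge x'|}$ of the identity. We refer to this as \emph{bounded distortion}.

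\begin{lemma}\label{lem:null}
For all $\varphi\in\cD$ and all $j$, we have $\nu^\pm_\varphi(\partial U_j^\pm)=0$.
\end{lemma}

\begin{proof}
We treat $\nu=\nu^+_\varphi$; the other case is symmetric. Let $O_n$ be the disjoint union of the sets $\gamma_w\interior U_k^+$, over the words $w\colon j\to k$ of length $n$ such that $\gamma_wU_k^+$ meets $\partial U_j^+$. By \eqref{eq:conformal} and bounded distortion, $\nu(\partial U_j^+)\leq C\nu(O_n)$. There is $n_1$ such that every $\interior U_k^+$ contains a set $\gamma_uU^+_{k'}$ with $u\colon k\to k'$ of length $n_1$. Bounded distortion then gives $\nu(O_{n+n_1})\leq(1-c)\nu(O_n)$.
\end{proof}

We can therefore define measures on $\Sigma^+$, and on the backward paths preceding a given $x$, by
\[
d\nu_\varphi(x)=e^{\varphi(b^+(F(x)))}d\nu^+_\varphi(x^+),\qquad d\nu^x_\varphi(y)=e^{\varphi(b^-(F(y,x)))}d\nu^-_\varphi(y^-).
\]
By \eqref{eq:conformal} and \eqref{eq:cocycle},
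\begin{equation}\label{eq:jacobian}
d\nu_\varphi(wx)=e^{-\varphi(\sK_w(x))}d\nu_\varphi(x),\qquad d\nu_\varphi^x(yw)=e^{-\varphi(\sK_w(x))}d\nu_\varphi^{wx}(y).
\end{equation}

\subsection{Components}
Define $\Xi(y,x,h)=\Gamma F(y,x)h\in\Omega$ for $h\in H$. By \eqref{eq:cocycle}, $\Xi$ is invariant under
\[
\varsigma(y,\se x,h)=(y\se,x,\ell_\se(x)^{-1}h).
\]
It is proper on each set $\{|\psi(\sa(h))|\leq R\}$, by fact (4) of Section~\ref{sec:anosov}. For large $R$ this set meets every $\varsigma$-orbit. The local pullback of $m_{\varphi,\psi}$ under $\Xi$ is
\begin{equation}\label{eq:liftmeasure}
d\widetilde m_{\varphi,\psi}=e^{(\varphi-\psi)(\sa(h))}\,d\nu^x_\psi(y)\,d\nu_\varphi(x)\,dh.
\end{equation}
The same holds for $m_{\psi,\varphi}$ with the forms exchanged. By Proposition~\ref{prop:markov}(3) and Lemma~\ref{lem:null}, almost every fiber of $\Xi$ is a single $\varsigma$-orbit, for each of these measures.

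\begin{lemma}\label{lem:recode}
We can change the graph and the frames $g_j$, keeping Proposition~\ref{prop:markov}(1)--(2) and \eqref{eq:cocycle}--\eqref{eq:liftmeasure}, so that:
\begin{enumerate}
\item the graph is aperiodic and the image of each $\ell_w(x)$ in $H$ lies in $H^\circ$;
\item the image $\vartheta(w)$ of $\ell_w(x)$ in $\mathsf C$ does not depend on $x$, and the values of $\vartheta$ on the loops at some vertex $j_0$ are dense in $\mathsf C$;
\item $\Omega_0:=\Xi(\Sigma\times H^\circ)$ is closed, and almost every fiber of $\Xi\colon\Sigma\times H^\circ\to\Omega_0$ is a single $\varsigma$-orbit;
\item the finitely many distinct $M_\Theta$-translates of $\Omega_0$ cover $\Omega$, and their pairwise intersections are null for every $m_{\varphi,\varphi'}$.
\end{enumerate}
\end{lemma}

The sets in (4) are the \emph{components} $Z$.

\begin{proof}
Since $N^\pm\subset G_\nc$, the image of $\ell_\se(x)$ in $G/G_\nc$ is that of $g_j^{-1}\gamma_\se g_k$, for $\se\colon j\to k$. As $H/H_\nc\to G/G_\nc$ has finite kernel, the image of $\ell_\se(x)$ in $H/H_\nc$ is locally constant in $x$. Take as new vertices the words $u\colon j\to k$ of a fixed large length, with $U_u^+=\gamma_uU_k^+$, $U_u^-=U_j^-$, and $g_u=g_j$. Proposition~\ref{prop:markov} persists, and now the image $\vartheta(w)\in H/H_\nc$ depends only on $w$.

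We claim that the labels of the loops at a vertex $j$ generate $\Gamma$. Choose a loop whose label $\gamma$ has its attracting and repelling flags $(\gamma_+,\gamma_-)$ in $\interior R_j$. Let $g\in\Gamma$. The pair $(\gamma_+,g\gamma_-)$ is transverse, since $\Gamma$ is torsion-free and hyperbolic. For large $n$ it lies in the interiors of both $\gamma^nR_j$ and $g\gamma^{-n}R_j$. Apply Proposition~\ref{prop:markov}(3) to a nearby pair avoiding all translates of boundaries. It shows that $\gamma^{-n}g\gamma^{-n}$ or its inverse labels a loop at $j$, which proves the claim.

The closure of the values of $\vartheta$ on these loops is a closed subsemigroup of a compact group, hence a subgroup. It maps onto $G/G_\nc$ by Zariski density, so it contains the open subgroup $\mathsf C$ of $H/H_\nc$.

Now form the covering graph with vertices $(j,\bar h)$, $\bar h\in H/H^\circ$, in which $\se\colon j\to k$ lifts to the edges $(j,\vartheta(\se)\bar h)\to(k,\bar h)$. Give $(j,\bar h)$ the frame $g_j\dot h$, where $\dot h\in K\cap L$ represents $\bar h$ and $\dot 1=1$. The new cocycle has values in $H^\circ$, and the new space $\Sigma\times H^\circ$ is identified with the old $\Sigma\times H$. The connected components of the covering graph are strongly connected, and right multiplication by $H/H^\circ$ permutes them transitively. Their images under $\Xi$ are closed. These images cover $\Omega$ with null overlaps, because almost every fiber is one orbit.

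Keep the component of $j_0=(j,1)$. If it has period $d$, keep only the vertices in the cyclic class of $j_0$ and use words of length $d$ as edges. This changes neither $\Omega_0$ nor the loops at $j_0$.
\end{proof}

We use this coding from now on.

\subsection{Thermodynamics}
Fix $\theta\in[\theta_0,1)$ and a compact set $\cK\subset\cD$. Constants may depend on both. Let $\Lip_\theta f$ be the least $C$ such that $\|f(x)-f(x')\|\leq C\theta^{|x\wedge x'|}$, and let $\|f\|_\theta=\|f\|_\infty+\Lip_\theta f$. For a complex linear form $\zeta$ on $\LieA_\Theta$, put
\[
\cL_\zeta f(x)=\sum_\se e^{-\zeta(\sK_\se(x))}f(\se x).
\]
For $\varphi\in\cD$, \eqref{eq:jacobian} shows that $\cL_\varphi^*$ fixes $\nu_\varphi$ and that $\cL_\varphi$ fixes the total mass function $x\mapsto|\nu^x_\varphi|$. By the Ruelle--Perron--Frobenius theorem and perturbation theory \cite[Chapters 2 and 4]{PP90}, for $\zeta$ in a complex neighborhood of $\cK$ we have
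\begin{equation}\label{eq:RPF}
\cL_\zeta^nf=e^{n\Pr(\zeta)}\hat\nu_\zeta(f)E_\zeta+O(e^{-cn}\|f\|_\theta).
\end{equation}
Here the leading eigenvalue $e^{\Pr(\zeta)}$, eigenfunctional $\hat\nu_\zeta$, and eigenfunction $E_\zeta$ are holomorphic in $\zeta$, and $\hat\nu_\zeta(1)=\hat\nu_\zeta(E_\zeta)=1$. For $\varphi\in\cD$ we have $\Pr(\varphi)=0$, and $\hat\nu_\varphi$ and $E_\varphi(x)$ are positive multiples of $\nu_\varphi$ and $|\nu_\varphi^x|$.

For $\varphi\in\cK$, let $\sm=E_\varphi\hat\nu_\varphi$ be the Gibbs probability measure, and put
\[
p_w(x)=e^{-\varphi(\sK_w(x))}E_\varphi(wx)/E_\varphi(x).
\]
Then $\sum_{|w|=n}p_w=1$ and $\int\sum_{|w|=n}p_w(x)f(wx)\,d\sm(x)=\int f\,d\sm$. Moreover,
\begin{equation}\label{eq:gibbs}
\Bigl|\log\frac{p_w(x)}{p_w(x')}\Bigr|\leq C\theta^{|x\wedge x'|},\qquad p_w\geq c^{|w|},\qquad\sm[uw]\geq c^{|w|}\sm[u].
\end{equation}

\section{Non-integrability of the holonomy}\label{sec:nonint}

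Let $\pi$ be an irreducible unitary representation of $H^\circ$. For a word $u$, define
\[
t_\alpha(u)=\max_z\|\Ad(\ell_u(z))|_{\LieN^+_\alpha}\|,\qquad D(u)=\max_{\alpha\in\Theta}|\pi|_\alpha t_\alpha(u).
\]
By bounded distortion, every $z$ attains $t_\alpha(u)$ up to a bounded factor. By \eqref{eq:cocycle} and \eqref{eq:anosov},
\begin{equation}\label{eq:Dprops}
D(wu)\leq C\theta_0^{|w|}D(u),\qquad D(uw)\leq C\theta_0^{|w|}D(u),\qquad D(u\se)\geq cD(u).
\end{equation}
For $X\in\LieN^+$ and $Y\in\LieN^-$, put
\[
\mathsf B_{u,z}(X,Y)=\sum_{\alpha\in\Theta}p\bigl[Y_\alpha,\Ad(\ell_u(z))X_\alpha\bigr]\in\LieH.
\]
The next lemma linearizes $\pi(\Delta_w)$ with an error that is small relative to $D(u)$, however unequal the numbers $|\pi|_\alpha$ and $t_\alpha(u)$ may be.

\begin{lemma}\label{lem:linear}
There exists $n_0$ such that the following holds. Let $|u|\geq n_0$, $x=uz$, $x'=uz'$, and let $w$ be any word preceding $u$. Put $X=\log n^+(\bar u,z,z')$ and $Y=-\log n^-(\bar w,x)$. Then $\|\pi(\Delta_w(x,x'))-1\|\leq CD(u)$ and
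\[
\bigl\|\pi(\Delta_w(x,x'))-1-d\pi(\mathsf B_{u,z}(X,Y))\bigr\|\leq CD(u)\bigl(D(u)+\theta_0^{|u|}\bigr).
\]
\end{lemma}

\begin{proof}
Let $X'=\Ad(\ell_u(z))X$. The vectors $X$ and $Y$ are bounded, and $\|X'\|\leq C\theta_0^{|u|}$. So for large $n_0$ and $\sigma\in[0,1]$ we can write
\[
e^Ye^{\sigma X'}\in N^+\Delta(\sigma)n(\sigma),\qquad\Delta(\sigma)\in L,\quad n(\sigma)\in N^-,
\]
with $\log n(\sigma)=Y+O(\theta_0^{|u|})$. We have $\Delta(0)=1$, and $\Delta(1)=\Delta_w(x,x')$ by \eqref{eq:unstable} and \eqref{eq:temporal}. Differentiating the decomposition gives
\begin{equation}\label{eq:ode}
\frac{d}{d\sigma}\pi(\Delta(\sigma))=\pi(\Delta(\sigma))\,d\pi(W(\sigma)),\qquad W(\sigma)=\sum_{\mathbf k}p\bigl(\Ad(n(\sigma))X'_{\mathbf k}\bigr).
\end{equation}

If $\mathbf k$ is the basis vector of $\alpha$, the corresponding term is $p[(\log n(\sigma))_\alpha,X'_\alpha]$. It differs from $p[Y_\alpha,X'_\alpha]$ by an element of $\LieH_\alpha$ of norm at most $C\theta_0^{|u|}t_\alpha(u)$.

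Now let $\sum_\alpha k_\alpha\geq2$. The space $\LieN^+_{\mathbf k}$ is spanned by iterated brackets of the $\LieN_\alpha^+$. Hence
\[
\|X'_{\mathbf k}\|\leq C\prod_\alpha t_\alpha(u)^{k_\alpha}\leq C\theta_0^{|u|}\min_{\alpha:\,k_\alpha>0}t_\alpha(u).
\]
Also, $\Ad(n(\sigma))$ is a linear combination of products of operators $\ad(Y')$ with $Y'\in\bigcup_\alpha\LieN^-_\alpha$. If such a product maps $\LieN^+_{\mathbf k}$ nontrivially into $\LieL$, then the bracket taken last lies in $[\LieN_\alpha^-,\LieN_\alpha^+]$ for some $\alpha$ with $k_\alpha>0$. So the term of index $\mathbf k$ lies in $\sum_{k_\alpha>0}\LieH_\alpha$. By \eqref{eq:casimir}, its image under $d\pi$ has norm at most $C\theta_0^{|u|}D(u)$.

Thus $d\pi(W(\sigma))=d\pi(\mathsf B_{u,z}(X,Y))+O(\theta_0^{|u|}D(u))$, and this operator has norm $O(D(u))$. Integrating \eqref{eq:ode} proves the first estimate. Inserting the first estimate, valid for all $\sigma$, into \eqref{eq:ode} proves the second.
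\end{proof}

\begin{lemma}\label{lem:lower}
For every $\omega\in V_\pi$, the bilinear map $(X,Y)\mapsto d\pi(\mathsf B_{u,z}(X,Y))\omega$ has norm at least $cD(u)\|\omega\|$.
\end{lemma}

\begin{proof}
Write $\ell_u(z)=k_1a_bk_2$, where $k_1,k_2\in K\cap L$ and $b\in\LieA$ satisfies $\beta(b)\geq0$ for all $\beta\in\Pi\setminus\Theta$. The norm of $\Ad(\ell_u(z))$ on $\LieN_\alpha^+$ is then $e^{-\alpha(b)}$, so $e^{-\alpha(b)}\geq ct_\alpha(u)$. For $X_0\in\LieG_{-\alpha}$ and $Y_0\in\LieG_\alpha$,
\[
\mathsf B_{u,z}\bigl(\Ad(k_2^{-1})X_0,\Ad(k_1)Y_0\bigr)=e^{-\alpha(b)}\Ad(k_1)p[Y_0,X_0].
\]
Let $X_0$ and $Y_0$ run over fixed bases. By Lemma~\ref{lem:ideals}, the vectors $p[Y_0,X_0]$ span $\LieH_\alpha$, on which $\Ad(k_1)$ acts isometrically. By \eqref{eq:casimir}, the norm in question is at least $ct_\alpha(u)|\pi|_\alpha\|\omega\|$ for every $\alpha$.
\end{proof}

\begin{lemma}\label{lem:nonconc}
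There exist $n_1$ and $c>0$ such that, for all $(y,x)\in\Sigma$ and all linear forms $\lambda^\pm$ of norm one on $\LieN^\pm$:
\begin{enumerate}
\item there is a word $u'$ of length $n_1$ with $|\lambda^+(\log n^+(y,x,x'))|\geq c$ for all $x'\in[u']$;
\item there are words $w',w''$ of length $n_1$ such that, for all $y',y''$,
\[
|\lambda^-(\log n^-(y'w',x))-\lambda^-(\log n^-(y''w'',x))|\geq c.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $U_j^\pm$ are Zariski dense. So neither $x'\mapsto\lambda^+(\log n^+(y,x,x'))$ nor $y'\mapsto\lambda^-(\log n^-(y',x))$ is constant. Their oscillations depend continuously on $(y,x,\lambda^\pm)$, which ranges over a compact set, and are therefore bounded below. Uniform continuity provides the words.
\end{proof}

\begin{proposition}\label{prop:UNI}
There exist $n_0$ and $\epsilon_0\in(0,1)$ such that the following holds for all $\pi$ and $\varphi\in\cK$. If $|u|\geq n_0$, $D(u)\leq\epsilon_0$, $N\geq n_0$, $x\in[u]$, and $\omega\in V_\pi$, then
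\[
\frac1{\sm[u]}\int_{[u]}\;\min_{\omega'\in V_\pi}\sum_{|w|=N}p_w(x)\bigl\|\pi(\Delta_w(x,x'))^{-1}\omega-\omega'\bigr\|^2\,d\sm(x')\geq cD(u)^2\|\omega\|^2.
\]
The constant $c$ does not depend on $N$.
\end{proposition}

\begin{proof}
Assume $\|\omega\|=1$. Write $x=uz$ and $x'=uz'$, and let $X(z')$ and $Y(w)$ be as in Lemma~\ref{lem:linear}. Put $\mathsf b(X,Y)=d\pi(\mathsf B_{u,z}(X,Y))\omega$. Taking adjoints in that lemma gives
\begin{equation}\label{eq:lin2}
\pi(\Delta_w(x,x'))^{-1}\omega=\omega-\mathsf b(X(z'),Y(w))+O\bigl(D(u)(\epsilon_0+\theta_0^{n_0})\bigr).
\end{equation}
By Lemma~\ref{lem:lower}, there are a unit vector $Y_0$ and a real linear form $\lambda$ of norm one on $V_\pi$ such that $\lambda\circ\mathsf b(\cdot,Y_0)$ has norm at least $cD(u)$. By Lemma~\ref{lem:nonconc}(1), the form $\lambda\circ\mathsf b(X(z'),\cdot)$ has norm at least $cD(u)$ for all $z'$ in some cylinder $[u']$ of length $n_1$. By \eqref{eq:gibbs}, $\sm[uu']\geq c\,\sm[u]$.

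Fix such a $z'$ and take $n_0\geq n_1$. Lemma~\ref{lem:nonconc}(2) gives two sets of words of length $N$, those ending in $w'$ and those ending in $w''$. They have total weights $p_{w'}(x)\geq c$ and $p_{w''}(x)\geq c$. The values of $\mathsf b(X(z'),Y(w))$ on the first set are at distance at least $cD(u)$ from those on the second. For small $\epsilon_0$ and large $n_0$, the error in \eqref{eq:lin2} is less than a quarter of this distance. The minimum in the statement is then at least $cD(u)^2$ for all $x'\in[uu']$.
\end{proof}

\section{Spectral bounds for the transfer operators with holonomy}\label{sec:spectra}

For $f\colon\Sigma^+\to V_\pi$, define
\[
\cL_{\varphi,\pi}f(x)=\sum_\se e^{-\varphi(\sK_\se(x))}\pi(\ell_\se(x))^{-1}f(\se x).
\]
For the character $\pi=e^{i\xi\circ\sa}$, this is $\cL_{\varphi+i\xi}$.

\begin{theorem}\label{thm:spectral}
Let $\delta'>0$. There exist $A_0,A_1,C,c>0$ such that the following hold for all $\varphi\in\cK$, $\pi=e^{i\xi\circ\sa}\otimes\varpi$, $n\geq0$, and $f$.
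\begin{enumerate}
\item If $|\pi|\geq\delta'$, then
\[
\|\cL^n_{\varphi,\pi}f\|_\infty\leq C(2+\|\pi\|)^{A_0}e^{-cn}\|f\|_\theta.
\]
\item If $\|\xi\|\leq1$, and $\varpi$ is nontrivial and factors through $\mathsf C$, then
\[
\|\cL^n_{\varphi,\pi}f\|_\infty\leq C\exp\bigl(-cn\log^{-A_1}(2+\|\pi\|)\bigr)\|f\|_\theta.
\]
\end{enumerate}
\end{theorem}

Conjugating by $E_\varphi$, it suffices to prove these bounds for
\[
f_n(x)=\sum_{|w|=n}p_w(x)\pi(\ell_w(x))^{-1}f(wx).
\]
Note that $\|f_n\|_\infty$ is nonincreasing in $n$.

\begin{proof}[Proof of Theorem~\ref{thm:spectral}(1)]
\emph{Step 1: a norm adapted to $\pi$.} Take $n_0$ and $\epsilon_0$ from Section~\ref{sec:nonint}. Let $\mathcal P$ be the set of words $u$ with $|u|\geq n_0$ and $D(u)\leq\epsilon_0$ which have no proper prefix with these two properties. Their cylinders partition $\Sigma^+$. By \eqref{eq:Dprops} and $|\pi|\geq\delta'$,
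\begin{equation}\label{eq:atoms}
c\leq D(u)\leq\epsilon_0\quad\text{and}\quad|u|\leq C\log(2+|\pi|)\qquad\text{for all }u\in\mathcal P.
\end{equation}
Put $\mathsf d(u)=D(u)+\theta^{|u|}$. Define a function $f^\sharp$, constant on each $[u]$ with $u\in\mathcal P$, by
\[
f^\sharp|_{[u]}=\sup_{x\neq x'\in[u]}\frac{\|f(x)-f(x')\|}{\mathsf d(x\wedge x')}.
\]
Then $f^\sharp\leq\Lip_\theta f$. We write $\|\cdot\|_2$ for the norm in $L^2(\sm)$.

Let $N\geq n_0$ be large; no constant below depends on it. Let $u\in\mathcal P$, $x,x'\in[u]$, and $|w|=N$. By \eqref{eq:Dprops}, $D(wu)\leq\epsilon_0$, so $wu$ has a prefix in $\mathcal P$. Therefore
\begin{equation}\label{eq:pullback}
\|f(wx)-f(wx')\|\leq C\theta^N\mathsf d(x\wedge x')f^\sharp(wx),\qquad\mathsf d(x\wedge x')\leq C.
\end{equation}

\emph{Step 2: a Lasota--Yorke inequality.} By \eqref{eq:gibbs} and Lemma~\ref{lem:linear}, the operators $p_w(x)\pi(\ell_w(x))^{-1}$ and $p_w(x')\pi(\ell_w(x'))^{-1}$ differ by at most $Cp_w(x)\mathsf d(x\wedge x')$. Combine this with \eqref{eq:pullback}, and use \eqref{eq:gibbs} and \eqref{eq:pullback} again to move the base point within $[u]$. We get, for every $x$,
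\[
f_N^\sharp(x)\leq C\sum_{|w|=N}p_w(x)\bigl(\theta^Nf^\sharp(wx)+\|f(wx)\|\bigr).
\]
By Jensen's inequality and the invariance of $\sm$,
\begin{equation}\label{eq:LY}
\|f_N^\sharp\|_2^2\leq C\theta^{2N}\|f^\sharp\|_2^2+C\|f\|_2^2.
\end{equation}

\emph{Step 3: the variance.} Put $r_w(x)=\pi(\ell_w(x))^{-1}f(wx)-f_N(x)$. Since $\pi$ is unitary,
\begin{equation}\label{eq:variance}
\int\sum_{|w|=N}p_w(x)\|r_w(x)\|^2\,d\sm(x)=\|f\|_2^2-\|f_N\|_2^2.
\end{equation}
For $x,x'\in[u]$, we have $\pi(\ell_w(x'))^{-1}=\pi(\Delta_w(x,x'))^{-1}\pi(\ell_w(x))^{-1}$. Hence \eqref{eq:pullback} gives
\[
\bigl\|\pi(\Delta_w(x,x'))^{-1}f_N(x)-f_N(x')\bigr\|\leq\|r_w(x)\|+\|r_w(x')\|+C\theta^Nf^\sharp(wx).
\]
Square this, sum against $p_w(x)$, average over $x'\in[u]$, and integrate over $x\in\Sigma^+$. The vector $f_N(x')$ does not depend on $w$. So by Proposition~\ref{prop:UNI} and \eqref{eq:atoms}, the left hand side is at least $c\|f_N\|_2^2$. On the right we use $p_w(x)\leq Cp_w(x')$ and \eqref{eq:variance}. The result is
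\[
c\|f_N\|_2^2\leq C\bigl(\|f\|_2^2-\|f_N\|_2^2\bigr)+C\theta^{2N}\|f^\sharp\|_2^2.
\]
Thus, for some $c_1\in(0,1)$ independent of $N$,
\begin{equation}\label{eq:contract}
\|f_N\|_2^2\leq(1-2c_1)\|f\|_2^2+C\theta^{2N}\|f^\sharp\|_2^2.
\end{equation}

\emph{Step 4: conclusion.} Put $\mathcal E(f)=\|f\|_2^2+c_2\|f^\sharp\|_2^2$. Choose $c_2$ small, and then $N$ large. By \eqref{eq:LY} and \eqref{eq:contract}, $\mathcal E(f_N)\leq(1-c_1)\mathcal E(f)$. Iterating gives $\mathcal E(f_{kN})\leq C(1-c_1)^k\|f\|_\theta^2$. Finally, every function $g$ satisfies
\[
\|g\|_\infty^2\leq C\,\mathcal E(g)\max_{u\in\mathcal P}\sm[u]^{-1},
\]
and the maximum is at most $(2+|\pi|)^C$ by \eqref{eq:gibbs} and \eqref{eq:atoms}.
\end{proof}

For the second part we quote three facts about the compact connected semisimple group $\mathsf C$. Every element is a commutator, by Got\^o's theorem. The pairs which generate a dense subgroup form a nonempty open set \cite{Fie99}. For each such pair there exist $c,A>0$ such that, in every nontrivial irreducible representation $\varpi$, every unit vector is moved a distance at least $c\log^{-A}(2+\|\varpi\|)$ by one of the two elements \cite[Theorem 6]{Var13}.

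\begin{proof}[Proof of Theorem~\ref{thm:spectral}(2)]
Let $T_n$ be the set of elements $\vartheta(w)\vartheta(w')^{-1}$, where $w,w'$ are loops at $j_0$ of length $n$. By aperiodicity, $T_n\subset T_{n'}$ for all large $n'$. The union of the $T_n$ contains all commutators of values of $\vartheta$ on loops at $j_0$, so it is dense by Lemma~\ref{lem:recode}. Hence, for some $n_2$, two commutators of elements of $T_{n_2}$ generate a dense subgroup.

If two unitary operators each send a unit vector $\omega$ to within $\epsilon$ of the circle $e^{i\R}\omega$, their commutator moves $\omega$ by at most $4\epsilon$. So for each $\omega\in V_\pi$ there are loops $w,w'$ of length $n_2$ with
\begin{equation}\label{eq:projgap}
\operatorname{dist}\bigl(\varpi(\vartheta(w))^{-1}\omega,\;e^{i\R}\varpi(\vartheta(w'))^{-1}\omega\bigr)\geq\epsilon\|\omega\|,\qquad\epsilon=c\log^{-A}(2+\|\pi\|).
\end{equation}
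We may assume $\epsilon<1/2$.

Since $\vartheta(w)$ does not depend on $x$ and $\|\xi\|\leq1$, we have $\Lip_\theta f_N\leq\theta^N\Lip_\theta f+C_0\|f\|_\infty$ with $C_0$ independent of $\pi$ and $N$. Use the norm $\max\{\|f\|_\infty,\Lip_\theta f/(4C_0)\}$, and suppose that $f$ has norm at most one. Choose a word $u_1$ ending at $j_0$, of length $O(\log(1/\epsilon))$, such that $4C_0\theta^{|u_1|}\leq\epsilon/8$ and $\theta^{|u_1|}\leq1/4$. Fix $x_1\in[u_1]$, and apply \eqref{eq:projgap} to $\omega=\varpi(\vartheta(u_1))^{-1}f(x_1)$.

Given $x$, choose a word $u_2$ of a fixed length from $j_0$ to the initial vertex of $x$, and let $N=|u_1|+n_2+|u_2|$. Then $f_N(x)$ is an average of vectors in the unit ball. Consider the two vectors indexed by $u_1wu_2$ and $u_1w'u_2$. Their weights are at least $\epsilon^C$. If $\|\omega\|\leq1/2$, both have norm at most $3/4$. Otherwise they are at distance at least $\epsilon/4$ from each other, by \eqref{eq:projgap}. In either case $\|f_N(x)\|\leq1-\epsilon^{C'}$ for a constant $C'\geq1$. Also $\Lip_\theta f_N/(4C_0)\leq1/2$. So the norm is contracted by the factor $1-\epsilon^{C'}$ in $N=O(\log(1/\epsilon))$ steps, and iteration proves (2).
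\end{proof}

\section{Local mixing}\label{sec:mixing}

We prove Theorem~\ref{thm:main}, taking $\cK=\{\psi_\sv:\sv\in\mathcal V\}$ and $\theta=\theta_0^\eta$. Since $M_\Theta$ commutes with $A_\Theta$ and preserves all our measures, it suffices to treat the integral over the component $\Omega_0$. We normalize $\|\phi_1\|_{C^\eta}=\|\phi_2\|_{C^\eta}=1$.

\subsection{The pressure}

\begin{lemma}\label{lem:pressure}
Let $\varphi=\psi_\sv\in\cK$. Then $d\Pr(\varphi)(\zeta)=-\tau\zeta(\sv)$ for some $\tau>0$, and $d^2\Pr(\varphi)$ is positive definite on $\LieA_\Theta^*$.
\end{lemma}

\begin{proof}
Write $\sK(\se x)=\sK_\se(x)$ and $\mathbf m=\int\sK\,d\sm$. Then $d\Pr(\varphi)(\zeta)=-\zeta(\mathbf m)$ by \cite[Proposition 4.10]{PP90}, and $\psi(\mathbf m)>0$ by \eqref{eq:anosov}. So $\{\Pr=0\}$ is a hypersurface near $\varphi$, and it contains $\cD$. By strict concavity, $\sv'\mapsto\psi_{\sv'}$ is injective on unit vectors. By invariance of domain, $\cD$ contains a neighborhood of $\varphi$ in this hypersurface. Every $\varphi'\in\cD$ satisfies $\varphi'(\sv)\geq\psi_\Gamma(\sv)=\varphi(\sv)$. Hence $\mathbf m=\tau\sv$ by the Lagrange multiplier rule, and $\tau>0$ because $\psi(\sv)>0$.

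The Hessian is positive semidefinite. If it vanishes at $\xi\neq0$, then $\xi\circ\sK$ is cohomologous to a constant \cite[Proposition 4.12]{PP90}. Then $\cL_{\varphi+i\xi}$ has an eigenvalue of modulus one, contrary to \eqref{eq:smallfreq} and Theorem~\ref{thm:spectral}(1).
\end{proof}

\subsection{Fourier analysis}
For a function $\Psi$ on $\Sigma^+\times H^\circ$, put
\[
\mathcal T_\varphi^n\Psi(x,h)=\sum_{|w|=n}e^{-\varphi(\sK_w(x))}\Psi(wx,\ell_w(x)h),\qquad\widehat\Psi_\pi(x)=\int_{H^\circ}\Psi(x,h)\pi(h)\,dh.
\]
Then $(\mathcal T^n_\varphi\Psi)^{\wedge}_\pi=\cL^n_{\varphi,\pi}\widehat\Psi_\pi$. We write $\widehat\Psi_\xi$ when $\pi=e^{i\xi\circ\sa}$, and $d\xi$ for the Plancherel measure on these characters. Put $s=1+A_1$. If $G$ has no compact factors, or if the test functions are $M_\Theta$-invariant, put $s=1$ instead.

\begin{proposition}\label{prop:LLT}
Let $Q\subset H^\circ$ be compact and $\delta\in(0,1)$. Let $\mathcal O\subset\LieA_\Theta^*$ be a Borel set containing the ball of radius $\delta$ about $0$ and contained in the unit ball. Suppose that $\Psi$ is supported in $\Sigma^+\times Q$, with $\|\Psi(\cdot,h)\|_\theta\leq1$ and $\|\Psi(x,\cdot)\|_{C^\eta}\leq1$. If $s=1$ and $G$ has compact factors, suppose also that $\Psi$ is $M_\Theta^\circ$-invariant. Then, uniformly in $\varphi\in\cK$ and $(x,h)\in\Sigma^+\times H^\circ$,
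\[
\mathcal T_\varphi^n\Psi(x,h)=\int_{\mathcal O}e^{-i\xi(\sa(h))}\cL^n_{\varphi+i\xi}\widehat\Psi_\xi(x)\,d\xi+O\bigl(e^{-cn^{1/s}}\bigr).
\]
\end{proposition}

\begin{proof}
The operators $\mathcal T^n_\varphi$ and $\cL^n_{\varphi,\pi}$ are uniformly bounded for the supremum norm. Convolve $\Psi$ in $h$ with a smooth bump function at scale $1/R$, where $R\geq2$. This changes both sides by $O(R^{-\eta})$. Applying powers of the Laplacian of $H^\circ$ to the bump function shows that the new $\Psi$ satisfies
\[
\|\widehat\Psi_\pi\|_\theta\leq C_k\min\{1,(R/\|\pi\|)^k\}\qquad\text{for all }k.
\]
Fourier inversion gives
\[
\mathcal T^n_\varphi\Psi(x,h)=\int\tr\bigl(\pi(h)^{-1}\cL^n_{\varphi,\pi}\widehat\Psi_\pi(x)\bigr)\,d\pi,
\]
where $d\pi$ is the Plancherel measure. The integral of $\dim\pi$ over $\{\|\pi\|\leq T\}$ grows polynomially in $T$.

The characters with $\xi\in\mathcal O$ give the main term. The range $\|\pi\|>R^2$ contributes $O(1/R)$, on taking $k$ large. By \eqref{eq:smallfreq}, Theorem~\ref{thm:spectral} applies to every other $\pi$, and its second case does not contribute when $s=1$. These $\pi$ contribute $O\bigl(R^C\exp(-cn\log^{1-s}R)\bigr)$. Take $\log R$ to be a small multiple of $n^{1/s}$.
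\end{proof}

\subsection{Correlation function}
Let $\chi_0=\max\{0,R-|\psi(\sa(h))|\}$ with $R$ large. Put $\chi=\chi_0/\sum_{n\in\Z}\chi_0\circ\varsigma^n$ and $\Phi_k=\chi\cdot(\phi_k\circ\Xi)$ for $k=1,2$. By \eqref{eq:anosov} and the properness of $\Xi$, these functions are supported in $\Sigma\times Q$ for a fixed compact set $Q$. They are $\theta$-Lipschitz in the symbolic variables and $\eta$-H\"older in $h$, with bounded norms. We have $\sum_n\Phi_k\circ\varsigma^n=\phi_k\circ\Xi$. By Lemma~\ref{lem:recode}(3),
\[
\int_{\Omega_0}\phi_1(xa_v)\phi_2(x)\,dm_\psi(x)=\sum_{n\in\Z}J_n(v),
\]
where
\[
J_n(v)=\int\Phi_1(\varsigma^n(y,x,ha_v))\Phi_2(y,x,h)\,d\widetilde m_{\psi,\psi}.
\]
By \eqref{eq:anosov}, for large $t$ and $\sv\in\mathcal V$ we have $J_n(t\sv)=0$ unless $ct\leq n\leq Ct$.

\begin{proposition}\label{prop:Jn}
There is a bounded holomorphic function $W$ on a complex neighborhood of $\cK$, bilinear in $(\phi_1,\phi_2)$, with the following properties. Let $\mathcal O$ be as in Proposition~\ref{prop:LLT} and of sufficiently small diameter. Then for all $\varphi\in\cK$, $v\in\LieA_\Theta$, and $n\geq1$,
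\[
e^{(\psi-\varphi)(v)}J_n(v)=\int_{\mathcal O}e^{i\xi(v)+n\Pr(\varphi+i\xi)}W(\varphi+i\xi)\,d\xi+O\bigl(e^{-cn^{1/s}}\bigr).
\]
Moreover, $W(\varphi)$ is the product of $m_{\psi,\varphi}|_{\Omega_0}(\phi_1)\,m_{\varphi,\psi}|_{\Omega_0}(\phi_2)$ and a positive number independent of $\phi_1,\phi_2$.
\end{proposition}

\begin{proof}
Define
\begin{align*}
\Psi_\zeta(x,h)&=e^{(\zeta-\psi)(\sa(h))}\int\Phi_2(y,x,h)\,d\nu^x_\psi(y),&f_\zeta(x)&=\int\Psi_\zeta(x,h)\,dh,\\
\Phi_{1,\zeta}(y,z,h)&=e^{(\psi-\zeta)(\sa(h))}\Phi_1(y,z,h).
\end{align*}
By \eqref{eq:jacobian} and \eqref{eq:liftmeasure}, $J_n(v)$ equals
\[
\int\sum_{|w|=n}e^{-\psi(\sK_w(z))}\iint\Phi_1(yw,z,h)\,\Phi_2\bigl(y,wz,\ell_w(z)ha_{-v}\bigr)\,d\nu_\psi^{wz}(y)\,dh\,d\nu_\psi(z).
\]
On the support of the integrand, $\sK_w(z)=v+O(1)$. So the weight $e^{(\psi-\varphi)(v)}e^{-\psi(\sK_w(z))}$ is at most $Ce^{-\varphi(\sK_w(z))}$, and the sum of the latter over $w$ is bounded.

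Let $m=\lfloor n/2\rfloor$, and let $u$ consist of the last $m$ edges of $w$. Replacing $\Phi_1(yw,z,h)$ by $\Phi_1(\bar u,z,h)$ changes $e^{(\psi-\varphi)(v)}J_n(v)$ by $O(\theta^m)$. Up to this error, $e^{(\psi-\varphi)(v)}J_n(v)$ equals
\[
\int\sum_{|u|=m}e^{-\varphi(\sK_u(z))}\int\Phi_{1,\varphi}(\bar u,z,h)\,\bigl(\mathcal T_\varphi^{n-m}\Psi_\varphi\bigr)\bigl(uz,\ell_u(z)ha_{-v}\bigr)\,dh\,d\nu_\psi(z).
\]
The Fourier coefficient of $\Psi_\varphi$ at $\xi$ is $f_{\varphi+i\xi}$. Apply Proposition~\ref{prop:LLT} and then \eqref{eq:RPF}. This gives the stated formula with $\hat\nu_\zeta(f_\zeta)W_m(\zeta)$ in place of $W(\zeta)$, where
\[
W_m(\zeta)=e^{-m\Pr(\zeta)}\int\sum_{|u|=m}e^{-\zeta(\sK_u(z))}E_\zeta(uz)\int\Phi_{1,\zeta}(\bar u,z,h)\,dh\,d\nu_\psi(z).
\]

Using $\cL_\zeta E_\zeta=e^{\Pr(\zeta)}E_\zeta$, we can write $W_m$ as a sum over words of length $m+1$. Comparing with $W_{m+1}$ gives
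\[
|W_{m+1}(\zeta)-W_m(\zeta)|\leq C\theta^me^{m(\Pr(\operatorname{Re}\zeta)-\operatorname{Re}\Pr(\zeta))}\leq C\theta^{m/2}
\]
on a small complex neighborhood of $\cK$. Hence $W_m$ converges exponentially fast to a holomorphic function $W_\infty$. Since $|e^{\Pr(\varphi+i\xi)}|\leq1$, the formula holds with $W(\zeta)=\hat\nu_\zeta(f_\zeta)W_\infty(\zeta)$.

By \eqref{eq:liftmeasure}, $\hat\nu_\varphi(f_\varphi)$ is a positive multiple of $\widetilde m_{\varphi,\psi}(\Phi_2)=m_{\varphi,\psi}|_{\Omega_0}(\phi_2)$. By \eqref{eq:jacobian}, $e^{-\varphi(\sK_u(z))}E_\varphi(uz)$ is a fixed positive multiple of the $\nu_\varphi^z$-measure of the backward paths ending in $u$. So $W_\infty(\varphi)$ is a positive multiple of $\widetilde m_{\psi,\varphi}(\Phi_1)=m_{\psi,\varphi}|_{\Omega_0}(\phi_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sv\in\mathcal V$ and $\varphi=\psi_\sv$, so that $\varphi(\sv)=\psi_\Gamma(\sv)$. All estimates are uniform in $\sv$.

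\emph{Step 1: summation over $n$.} Use the coordinates $\zeta=\varphi+z\langle\sv,\cdot\rangle+i\xi$, where $z=z_1+iz_2\in\mathbb C$ and $\xi(\sv)=0$. By Lemma~\ref{lem:pressure} and Taylor's formula, for small $z$ and small real $\xi$,
\begin{equation}\label{eq:RePr}
\operatorname{Re}\Pr(\zeta)\leq-\tau z_1+\tfrac\tau4|z_1|-c(z_2^2+\|\xi\|^2).
\end{equation}
Near the origin, the equation $\Pr(\zeta)=0$ has a unique solution $z=-q(\xi)$. This solution is simple, $q$ is holomorphic, and
\[
q(\xi)=\frac1{2\tau}d^2\Pr(\varphi)(\xi,\xi)+O(\|\xi\|^3).
\]
Choose $\delta_1$ small, and then $\delta_2$ so small that $|q(\xi)|<\delta_1/2$ for $\|\xi\|\leq\delta_2$. Let $\mathcal O$ correspond to $z\in i[-\delta_1,\delta_1]$ and $\|\xi\|\leq\delta_2$.

For large $t$, choose integers $ct\leq n_-\leq t/(2\tau)$ and $2t/\tau\leq n_+\leq Ct$ such that $J_n(t\sv)=0$ outside $n_-\leq n<n_+$. Sum Proposition~\ref{prop:Jn} over this range. For fixed $\xi$, the main term is a constant multiple of
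\[
\frac1{2\pi i}\int_{-i\delta_1}^{i\delta_1}e^{zt}\,\frac{e^{n_-\Pr(\zeta)}-e^{n_+\Pr(\zeta)}}{1-e^{\Pr(\zeta)}}\,W(\zeta)\,dz.
\]
The integrand is holomorphic, so we may move the contour to the right half of the circle $|z|=\delta_1$. On this circle the denominator is bounded away from zero. By \eqref{eq:RePr}, the term with $n_+$ is $O(e^{-ct})$ on the right half, and the term with $n_-$ is $O(e^{-ct})$ on the left half. Moving the latter term to the left half picks up the residue at $z=-q(\xi)$. Therefore
\begin{multline}\label{eq:exact}
e^{t(\psi(\sv)-\psi_\Gamma(\sv))}\int_{\Omega_0}\phi_1(xa_{t\sv})\phi_2(x)\,dm_\psi(x)\\
=\int_{\|\xi\|\leq\delta_2}e^{-tq(\xi)}b(\xi)\,d\xi+O\bigl(e^{-ct^{1/s}}\bigr).
\end{multline}
Here $b(\xi)$ is a positive constant times the value of $-W/\partial_z\Pr$ at $z=-q(\xi)$. It is bounded and holomorphic near $0$, and $b(0)$ is a positive multiple of $W(\varphi)$. If $\rank=1$, the integral means $b(0)$.

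\emph{Step 2: Laplace's method.} Let $d=\rank-1\geq1$. The Hessian of $q$ at $0$ is real and positive definite. By the holomorphic Morse lemma, $q=y_1^2+\dots+y_d^2$ in holomorphic coordinates $y(\xi)$ whose derivative at $0$ is real. For small $\delta_2$, the domain of integration is a graph $\operatorname{Im}y=O(\|\operatorname{Re}y\|^2)$. Deform it linearly into $\R^d$. During the deformation, $\operatorname{Re}\sum y_j^2\geq\frac12\|\operatorname{Re}y\|^2$. So, up to $O(e^{-ct})$, the integral equals
\[
\int_{y\in\R^d,\ \|y\|\leq\delta_3}e^{-t\|y\|^2}\tilde b(y)\,dy
\]
for some $\delta_3>0$. We may take $\delta_3$ small compared with the radius of a complex ball on which $\tilde b$ is bounded and holomorphic.

Let $\tilde b_N$ be the Taylor polynomial of $\tilde b$ of degree less than $2N$. By Cauchy's estimates, $|\tilde b-\tilde b_N|\leq C^{N+1}\|y\|^{2N}$ for $\|y\|\leq\delta_3$, and $|\tilde b_N|\leq C^{N+1}\|y\|^{2N}$ for $\|y\|>\delta_3$. Also,
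\[
\int_{\R^d}\|y\|^{2N}e^{-t\|y\|^2}\,dy\leq C^{N+1}N!\,t^{-N-d/2}.
\]
Odd monomials integrate to zero over $\R^d$. The integral in \eqref{eq:exact} is therefore
\[
t^{-d/2}\Bigl(\sum_{k<N}c_kt^{-k}+O\bigl(C^{N+1}N!\,t^{-N}\bigr)\Bigr)+O(e^{-ct}),
\]
where $|c_k|\leq C^{k+1}k!$ and $c_0$ is a positive multiple of $b(0)$.

\emph{Step 3: conclusion.} The inequality $e^{-y}\leq(N!)^s(y/s)^{-Ns}$ for $y>0$ shows that $t^{d/2}e^{-ct^{1/s}}\leq C^{N+1}(N!)^st^{-N}$. This proves \eqref{eq:main} for large $t$. Bounded $t$ is covered by enlarging $C$. Each $c_k$ is an analytic expression in finitely many Taylor coefficients of $q$ and $b$, so it is analytic in $\sv$. By uniqueness of asymptotic expansions, it does not depend on $\eta$, $\mathcal B$, or $\mathcal V$. The formula for $c_0$ follows from Proposition~\ref{prop:Jn} on summing over the components.
\end{proof}

\section{Translation flows and matrix coefficients}\label{sec:applications}

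\begin{proof}[Proof of Theorem~\ref{thm:translation}]
We may assume $Z=\Omega_0$. Run Section~\ref{sec:mixing} with $\varphi=\psi$, with $H^\circ$ replaced by $H^\circ/\exp(\ker\psi)$, and with $\LieA_\Theta^*$ replaced by the line $\R\psi$. Representations of this quotient are representations of $H^\circ$, so Theorem~\ref{thm:spectral} applies to them. Propositions~\ref{prop:LLT} and~\ref{prop:Jn} hold with the same proofs.

In Step 1 of the proof of Theorem~\ref{thm:main}, use the coordinate $\zeta=(1+z)\psi$. Lemma~\ref{lem:pressure} again gives \eqref{eq:RePr}, now without the variable $\xi$. So \eqref{eq:exact} says that the correlation is $\kappa\,\bar m(\phi_1)\bar m(\phi_2)+O(e^{-ct^{1/s}})$. Constant test functions show that $\kappa=1$. For the last assertion, note that $\bar m$ projects to the BMS probability measure of the translation flow, by Lemma~\ref{lem:recode}(4).
\end{proof}

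\begin{proof}[Proof of Theorem~\ref{thm:haar}]
Here $\Theta=\Pi$, so $\cone\setminus\{0\}$ lies in the open Weyl chamber. Fix any $\psi\in\cD$. We compare the Haar correlation with a BMS correlation of modified test functions.

Using a fixed cutoff, write $\phi_k(\Gamma g)=\sum_{\gamma\in\Gamma}\Phi_k(\gamma g)$ with $\Phi_k\in C^\eta_{\mathrm c}(G)$. Put
\[
\Phi_1^\flat(g)=\int_{N^+}\Phi_1(gn)\,dn,\qquad\Phi_2^\flat(g)=\int_{N^-}\Phi_2(gn)\,dn.
\]
For $g\in G$, define measures on $N^\pm$ by $d\lambda_g^\pm(n)=e^{\psi(b^\pm(gn))}d\nu^\pm_\psi((gn)^\pm)$. They are nonzero by Zariski density, and $\lambda^\pm_{\gamma g}=\lambda^\pm_g$ for $\gamma\in\Gamma$. For nonnegative $\chi\in C^\infty_{\mathrm c}(G)$, the function $\chi^\pm(g)=\int\chi(gn)\,d\lambda^\pm_g(n)$ is smooth and right $N^\pm$-invariant. Choose $\chi$ so that $\chi^\pm>0$ on a fixed compact set containing the supports of $\Phi_1$ and $\Phi_2$. Then $\Phi_1'=\Phi_1^\flat\chi/\chi^+$ and $\Phi_2'=\Phi_2^\flat\chi/\chi^-$ belong to $C^\eta_{\mathrm c}(G)$, and
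\begin{equation}\label{eq:match}
\int\Phi_1'(gn)\,d\lambda^+_g(n)=\Phi_1^\flat(g),\qquad\int\Phi_2'(gn)\,d\lambda^-_g(n)=\Phi_2^\flat(g).
\end{equation}
Let $\phi_k'$ be the corresponding functions on $\Gamma\backslash G$. With $v=t\sv$, the two correlations are the sums over $\gamma\in\Gamma$ of
\[
I_\gamma=\int_G\Phi_1(\gamma ga_v)\Phi_2(g)\,dg,\qquad I'_\gamma=\int_G\Phi_1'(\gamma ga_v)\Phi_2'(g)\,dm_\psi(g).
\]

Let $Q\subset G$ be a compact set supporting all four functions. Both integrals vanish unless $Q_\gamma=Q\cap\gamma^{-1}Qa_{-v}$ is nonempty. In that case $\mu(\gamma^{-1})=v+O(1)$. By the definition and continuity of $\psi_\Gamma$, there are at most $e^{\psi_\Gamma(v)+o(t)}$ such $\gamma$, uniformly in $\sv\in\mathcal V$.

Fix $g_\gamma\in Q_\gamma$. For $g\in Q_\gamma$, both $g_\gamma^{-1}g$ and $a_{-v}g_\gamma^{-1}ga_v$ are bounded. So for large $t$, the element $g_\gamma^{-1}g$ is close to a compact subset of $LN^-$. We can then write $g=g_\gamma\ell n^-n^+$, where $\ell$ lies in a fixed compact set $Q_L\subset L$, and $n^-$ and $a_{-v}n^+a_v$ are bounded. In particular, $n^+$ and $a_{-v}n^-a_v$ are within $O(e^{-ct})$ of the identity. In these coordinates, with compatible Haar measures,
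\[
dg=dn^+\,dn^-\,d\ell,\qquad dm_\psi=d\lambda^+_{g_\gamma\ell n^-}(n^+)\,d\lambda^-_{g_\gamma\ell}(n^-)\,d\ell.
\]

In $I_\gamma'$, replace $\Phi_2'(g)$ by $\Phi_2'(g_\gamma\ell n^-)$. By \eqref{eq:match}, the integral over $n^+$ then equals $e^{-\psi(v)}\Phi_1^\flat(\gamma g_\gamma\ell n^-a_v)$. Replace this by $e^{-\psi(v)}\Phi_1^\flat(\gamma g_\gamma\ell a_v)$ and integrate over $n^-$. Each replacement costs $O(e^{-\psi(v)-ct})$, by H\"older continuity. The same steps apply to $I_\gamma$, with $2\rho$ in place of $\psi$. Thus $e^{2\rho(v)}I_\gamma$ and $e^{\psi(v)}I'_\gamma$ both equal
\[
\int_{Q_L}\Phi_1^\flat(\gamma g_\gamma\ell a_v)\Phi_2^\flat(g_\gamma\ell)\,d\ell+O\bigl(e^{-ct}\|\phi_1\|_{C^\eta}\|\phi_2\|_{C^\eta}\bigr).
\]
Summing over $\gamma$, we find that
\[
e^{2\rho(v)-\psi_\Gamma(v)}\sum_\gamma I_\gamma=e^{\psi(v)-\psi_\Gamma(v)}\sum_\gamma I'_\gamma+O\bigl(e^{-ct/2}\|\phi_1\|_{C^\eta}\|\phi_2\|_{C^\eta}\bigr).
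\]
The theorem now follows from Theorem~\ref{thm:main} applied to $\phi_1'$ and $\phi_2'$.
\end{proof}

\end{document}
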